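\documentclass[twoside,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.7]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{example*}{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\sT}{\mathsf T}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dbb}[1]{[\![#1]\!]}

\title{\large\bfseries NON-RATIONALITY OF CUBIC FOURFOLDS\\
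FROM TORUS ACTIONS AND QUANTUM MULTIPLICATION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}
\small
\textbf{Abstract.}
We give a short proof of the theorem of Katzarkov, Kontsevich, Pantev and Yu that the very general cubic fourfold is irrational. A birational map to $\PP^4$ is replaced by a single smooth projective fivefold with a $\C^\times$-action. The WDVV relation shows that, after a change of basis, holomorphic two-forms on the fixed locus multiply classically in equivariant quantum cohomology. The invertibility of the Seidel element then forces the transcendental cohomology of the cubic to occur on a surface of geometric genus one, which contradicts Noether's formula. The proof uses neither weak factorization nor a blowup formula, and it requires no Gromov--Witten invariant of the cubic.
\end{quotation}

\tableofcontents

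\section{Introduction}

We present a direct route from Hodge theory and genus zero Gromov--Witten theory to the irrationality of the very general cubic fourfold. This theorem is due to Katzarkov, Kontsevich, Pantev and Yu \cite[Theorem~6.8]{KKPY}. Their idea, which we keep, is that the eigenvalues of quantum multiplication cut a Hodge structure into pieces that birational geometry must respect. They follow these pieces, the Hodge atoms, along a weak factorization by means of Iritani's blowup theorem \cite{Iritani-blowup} and a non-archimedean spectral decomposition theorem.

The method has since been streamlined and extended \cite{Guere,BMP,BFGMP,Guere-integral,Lectures}. In particular, Gu\'er\'e \cite{Guere} dispenses with the formal definition of atoms, and Benedetti, Fay, Gu\'er\'e, Manivel and Perrin \cite{BFGMP} dispense with the computation of quantum cohomology. These arguments still rest on Iritani's theorem. The preprint \cite{OpenAI} replaces that theorem by an induction based on the degeneration formula. Thus the hardest step in every proof known to us is a comparison of the Gromov--Witten theories of a variety and its blowup. Our proof has no such step. It takes place in the small equivariant quantum cohomology of one variety, and from Gromov--Witten theory it needs only the standard axioms and the existence of Seidel elements.

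\medskip

The argument runs as follows. Let $X$ be a rational fourfold with $h^{3,1}=1$. There is a smooth projective fivefold $W$ with a $\C^\times$-action whose fixed components are $X$, $\PP^4$, and varieties of dimension at most three. The Seidel element $s$ of the action operates by quantum multiplication on the part of the cohomology of the fixed locus where the Hodge type $(i,j)$ satisfies $i-j=2$. Its characteristic polynomial has coefficients in $\C[\lambda]\dbb{q}$, where $\lambda$ is the equivariant parameter and $q$ is the Novikov variable. The line $H^{3,1}(X)$ accounts for a simple root $\lambda+O(q)$. This root cannot lie in $\C[\lambda]\dbb q$, because $s$ divides a power of $q$. So it has a different Galois conjugate, which is again a simple root.

\begin{example*}
For the standard action on $\PP^1$ one has $s\star(s-\lambda)=q$. The two conjugate eigenvalues are $\frac12(\lambda\pm\sqrt{\lambda^2+4q})$, and each fixed point carries one of them.
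\end{example*}

The conjugate root belongs to a fixed component $F$ of dimension at most three. To analyze it we prove a decomposition theorem (Theorem~\ref{thm:decomposition}): after a change of basis, quantum multiplication by a holomorphic two-form on $F$ is the cup product. If $F$ is a surface, the eigenvalue that it carries therefore has multiplicity $p_g(F)$, and so $p_g(F)=1$. Threefolds are handled in the same way. This leads to the following.

\paragraph*{\bfseries Non-rationality criterion:}
\emph{A smooth complex projective fourfold with $h^{3,1}=1$, whose transcendental cohomology in degree four has rank at least $22$, is irrational.}

\begin{theorem*}[see Theorem~\ref{thm:cubic}]
A smooth complex cubic fourfold with no nonzero primitive rational Hodge class in degree four is irrational. In particular, the very general cubic fourfold is irrational.
\end{theorem*}

These are exactly the cubics treated in the proof of \cite[Theorem~6.8]{KKPY}.

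Several ingredients have a history. The variety $W$ is a birational cobordism in the sense of W\l odarczyk \cite{Wlodarczyk}. Relating the fixed components of such a space through Seidel operators is the strategy of Iritani \cite{Iritani-blowup}, who follows a conjecture of Teleman \cite{Teleman}. His work is the closest antecedent of ours, and our decomposition theorem is an elementary and much weaker relative of his Fourier transforms to fixed components. Sorting torus-fixed stable maps by the position of a distinguished component goes back to Givental's treatment of isolated fixed points \cite{Givental-equivariant,Givental-elliptic}. That a surface contributes one indivisible block is central to \cite{KKPY,Guere,OpenAI}, and a criterion of the above kind is obtained through atoms in \cite{BFGMP}. The rank bound for surfaces with $p_g=1$ belongs to the classical approach of Zarhin and Kulikov \cite{Zarhin,Kulikov}. What we add is the proof of Theorem~\ref{thm:decomposition} by a single WDVV relation, and the Galois conjugation argument, which crosses the whole cobordism in one step.

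\medskip

Section~\ref{sec:cobordism} constructs $W$. Section~\ref{sec:generalities} states the facts about equivariant quantum cohomology that we quote. Section~\ref{sec:decomposition} contains the decomposition theorem, and Section~\ref{sec:obstruction} derives the criterion and applies it to cubics.

\subsection*{Notation and conventions}

All varieties are complex, and $F$ below is smooth and projective.

\begin{description}[style=multiline,leftmargin=6.5em,itemsep=0pt]
\item[$G$] the group $\C^\times$, with $H^*_G(\mathrm{pt},\C)=\C[\lambda]$.
\item[$H(F)$] the even cohomology of $F$ with complex coefficients.
\item[$H^{(k)}(F)$] the subspace $\bigoplus_{i-j=k}H^{i,j}(F)$ of $H(F)$, for $k$ even.
\item[$\sT^2(F)$] the smallest rational Hodge substructure of $H^2(F,\Q)$ whose complexification contains $H^{2,0}(F)$.
\item[$\sT^4(X)$] the same for $H^4(X,\Q)$ and $H^{3,1}(X)$, when $X$ is a fourfold with $h^{4,0}=0$.
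\item[$R\subset R'$] the rings $\C[\lambda]\dbb q\subset\C[\lambda^{\pm1}]\dbb q$.
\item[$K$] an algebraic closure of the fraction field of $R'$. We write $V_K=V\otimes_\C K$.
\end{description}

\section{Birational cobordisms}\label{sec:cobordism}

We need a projective form of the cobordisms of \cite{Wlodarczyk} in which the two given varieties appear as fixed divisors. It can be written down with one linear system.

\begin{proposition}\label{prop:cobordism}
Let $X$ and $Y$ be birational smooth connected projective varieties of dimension $n\geq1$. There is a smooth connected projective $G$-variety $W$ of dimension $n+1$ which has $X$ and $Y$ as fixed components, with normal weights $1$ and $-1$, and whose other fixed components have dimension less than $n$.
\end{proposition}

\begin{proof}
Choose a common affine open subset $U$ of $X$ and $Y$ which misses an effective ample divisor in each. Its complement in each is of pure codimension one. Adding a large multiple of the ample divisor to this complement gives very ample effective divisors $D$ and $D'$ with supports $X\setminus U$ and $Y\setminus U$. The spaces
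\[
A_k=H^0(X,\cO(kD)),\qquad B_k=H^0(Y,\cO(kD'))
\]
form two increasing exhaustive filtrations of $\cO(U)$. Fix $N\geq3$ with $B_2\subset A_N$ and $A_2\subset B_N$, and put
\[
V=A_1\oplus A_2t\oplus B_2t^{N-1}\oplus B_1t^N\ \subset\ \cO(U)[t^{\pm1}].
\]
Let $W_0$ be the closure of the image of $U\times\C^\times$ under the linear system $V$, with $G$ acting by scaling $t$.

For $0\neq a\in A_1$, let $X_a\subset X$ be the affine open set where the section $a$ of $\cO(D)$ does not vanish. The ring $\cO(X_a)$ is generated by $A_1/a$ and contains every $A_k/a^k$. The chart $a\neq0$ of $W_0$ has coordinate ring $\C[V/a]$, which contains $\cO(X_a)$ and $at=a^2t/a$. Conversely, $V$ is spanned by elements $gt^k$ with $g\in A_{k+1}$, and
\[
gt^k/a=(g/a^{k+1})(at)^k\in\cO(X_a)[at].
\]
So this chart is $X_a\times\mathbb A^1$, with $G$ scaling the second factor. These charts show that $W_0$ contains $X$, embedded by $|D|$, as a fixed divisor of normal weight $1$, and that $W_0$ is smooth along $X$. Replacing $t$ by $t^{-1}$ gives the corresponding statement for $Y$.

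Let $W\to W_0$ be an equivariant projective resolution which is an isomorphism over the smooth locus \cite[Chapter~3]{Kollar-resolution}. By \cite{BB}, a fixed divisor in $W$ attracts a dense open set, either as $t\to0$ or as $t\to\infty$. Hence $X$ and $Y$ are the only fixed divisors.
\end{proof}

\section{Generalities on equivariant quantum cohomology}\label{sec:generalities}

This section fixes notation and records the standard results we use. Let $W$ be a smooth connected projective $G$-variety, and put
\[
H=H(W^G)=\bigoplus_F H(F),\qquad H^{(k)}=H^{(k)}(W^G),
\]
where $F$ runs over the fixed components. Restriction embeds the even part $H_G$ of $H_G^*(W,\C)$ in $H[\lambda]$, and $H_G[\lambda^{-1}]=H[\lambda^{\pm1}]$. The equivariant Poincar\'e pairing is
\[
(a,b)=\sum_F\int_F ab/e_G(N_{F/W}).
\]

\subsection{Localization}

Let $M_{n,\beta}$ be the moduli space of $n$-pointed genus zero stable maps to $W$ of class $\beta$. It has evaluation maps $\ev_i$ and an equivariant virtual cycle \cite{Behrend,GP}. Cycles have rational coefficients, so we pass freely between the stack and its projective coarse space. Fixed loci are given their reduced structure.

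For any projective $G$-scheme $M$, the localization theorems \cite{Quillen,EG} say that restriction and pushforward give isomorphisms
\[
H^*_G(M)[\lambda^{-1}]\cong H^*(M^G)[\lambda^{\pm1}],\qquad
\mathrm{CH}_*(M^G)_\Q[\lambda^{\pm1}]\cong\mathrm{CH}^G_*(M)_\Q[\lambda^{-1}].
\]
By the first, \emph{any cohomology class on $M^G$ is a localized equivariant class on $M$}. Its pullback by an equivariant morphism is computed on the fixed loci. By the second, and resolution of singularities, there are finitely many smooth connected projective varieties $Z$ mapping to $M_{n,\beta}^G$, and coefficients $c_Z\in\Q[\lambda^{\pm1}]$, such that
\begin{equation}\label{eq:localization}
\int_{[M_{n,\beta}]^\vir}\alpha=\sum_Zc_Z\int_Z\alpha
\qquad\text{for all }\alpha\in H^*(M_{n,\beta}^G)[\lambda^{\pm1}].
\end{equation}
We will never need to know the $Z$ or the $c_Z$.

\subsection{The quantum product}

Measure degrees of curves with a fixed ample line bundle. The small equivariant quantum product is defined by
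\[
(a\star b,c)=\sum_\beta q^{\deg\beta}\int_{[M_{3,\beta}]^\vir}\ev_1^*a\,\ev_2^*b\,\ev_3^*c .
\]
It makes $H_G\dbb q$ a commutative $R$-algebra with unit $1$, satisfies $(a\star b,c)=(a,b\star c)$, and reduces to the cup product modulo $q$ \cite{Givental-equivariant}. We extend it to $H\otimes R'$ and to $H_K$.

We use the WDVV relation at the level of cycles \cite{Behrend,Givental-equivariant}. A partition of $\{1,2,3,4\}$ into two pairs gives gluing maps
\[
\mathrm{gl}\colon M_{3,\beta_1}\times_WM_{3,\beta_2}\to M_{4,\beta_1+\beta_2},
\]
which identify the third marked points of the two curves. For a localized equivariant class $\alpha$ on $M_{4,\beta}$, the sum
\begin{equation}\label{eq:wdvv}
\sum_{\beta_1+\beta_2=\beta}\ \int_{\Delta^!([M_{3,\beta_1}]^\vir\times[M_{3,\beta_2}]^\vir)}\mathrm{gl}^*\alpha
\end{equation}
does not depend on the partition. Here $\Delta$ is the diagonal of $W$. Indeed, by the splitting axiom the sum is the integral of $\alpha$ times the pullback of the point class of $\overline M_{0,4}\cong\PP^1$.

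\begin{definition}
An $R'$-linear endomorphism of $H\otimes R'$ is \textbf{algebraic} if its coefficient at each monomial $q^d\lambda^m$ is induced by an algebraic cycle on $W^G\times W^G$ with rational coefficients.
\end{definition}

Each such coefficient is a sum of morphisms of rational Hodge structures, up to Tate twists. In particular, algebraic operators preserve every $H^{(k)}\otimes R'$. By \eqref{eq:localization}, the operator $a\star(-)$ is algebraic whenever the coefficients of $a$ are classes of algebraic cycles with rational coefficients.

\subsection{The Seidel element}

Seidel \cite{Seidel} attached an invertible quantum cohomology class to a Hamiltonian circle action, and McDuff and Tolman \cite{MT} computed its leading term. We quote the equivariant algebraic version \cite[\S8]{MO}, \cite[\S3]{Iritani-shift}.

\begin{theorem}\label{thm:seidel}
Let $X\subset W$ be a fixed divisor of normal weight $1$. There are $s,s'\in H_G\dbb q$, whose coefficients are classes of equivariant algebraic cycles with rational coefficients, and an integer $m\geq0$, such that
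\[
s\star s'=q^m,\qquad s\equiv[X]\pmod q.
\]
\end{theorem}

In the notation of \cite{Iritani-shift}, take $s=\mathbb S_1(0)1$ and $s'=\mathbb S_{-1}(0)1$ at $z=0$, with $Q^\beta=q^{\deg\beta}$. They are defined by pushing forward virtual cycles of sections of two $W$-bundles over $\PP^1$, so they are algebraic and involve no negative powers of $\lambda$ (Definition~3.9 and Remark~3.10 there). The product formula follows from Corollaries~3.15 and~3.16 there. The leading term is Theorem~3.14 modulo $Q$, with $F_{\min}=X$.

\section{A decomposition theorem}\label{sec:decomposition}

The aim of this section is to show that classes on $W^G$ which are insensitive to rational curves receive no quantum corrections, once the basis is suitably changed.

\subsection{Rationally constant classes}

Let $F$ be smooth and projective. Two points of $F$ are \textbf{linked} if they are equal or are joined by a connected chain of rational curves in $F$.

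\begin{definition}
A class $\eta\in H(F)$ is \textbf{rationally constant} if $g_1^*\eta=g_2^*\eta$ for every smooth connected projective variety $Z$ and all morphisms $g_1,g_2\colon Z\to F$ such that $g_1(z)$ and $g_2(z)$ are linked for all $z\in Z$. These classes form a subring $\cR(F)\subset H(F)$.
\end{definition}

Linked points lie on the same connected component. So $\cR=\cR(W^G)$ is the direct sum of the rings $\cR(F)$ over the fixed components, and it contains their units $1_F$. The next lemma is an easy case of Mumford's argument \cite{Mumford}.

\begin{lemma}\label{lem:constant}
For any $F$ we have $H^{2,0}(F)\subset\cR(F)$. If $F$ is a connected threefold which is not uniruled, then $H^{(2)}(F)\subset\cR(F)$.
\end{lemma}

\begin{proof}
Let $g_1,g_2$ be as in the definition and let $\omega$ be a holomorphic two-form. Chains of maps $\PP^1\to F$ from $g_1(z)$ to $g_2(z)$, for varying $z$, are parametrized by countably many smooth varieties. One of these, $Z'$, dominates $Z$. Over $Z'$, the maps $g_1$ and $g_2$ are connected by a sequence of morphisms $Z'\times\PP^1\to F$. Every holomorphic form on $Z'\times\PP^1$ is pulled back from $Z'$, so $g_1^*\omega=g_2^*\omega$.

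Now let $F$ be a non-uniruled threefold with ample class $h$. By hard Lefschetz, $H^{(2)}(F)=H^{2,0}(F)\oplus hH^{2,0}(F)$. We may assume $g_1\neq g_2$. Then a general point of $g_i(Z)$ lies on a rational curve. By countability, $g_i(Z)$ lies in an irreducible uniruled subvariety, which cannot be $F$. Thus $g_i(Z)$ is a point, a curve, or a uniruled surface. In each case $g_i^*\omega=0$, and so $g_i^*(h\omega)=0$, for $i=1,2$.
\end{proof}

\subsection{Exit maps}

Let $f\colon(C,p_1,\dots,p_n)\to W$ be a point of $M^G_{n,\beta}$. A connected finite cover $\widetilde G$ of $G$ acts on $C$, fixing the marked points and the nodes, so that $f$ is equivariant. Call a component of $C$ \textbf{still} if it is mapped into $W^G$, and \textbf{moving} otherwise.

The group $\widetilde G$ acts nontrivially on a moving component. Such a component therefore has at most two special points, and its tangent weights there are nonzero. On a still component the action is trivial, since either $f$ is nonconstant on it or it has three special points. Call a node \textbf{mixed} if it joins a still component to a moving one. Equivalently, exactly one of its two tangent weights is zero.

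Let $i,j,k$ be distinct indices. As $C$ is a tree, it has a unique component from which the paths to $p_i,p_j,p_k$ leave through three distinct special points. We call it the \textbf{center} of the triple. It is a still component.

\begin{definition}
Follow the path from the center toward $p_i$, and stop at the first mixed node, or at $p_i$ if there is none. Let $x_{i|jk}(f)\in W^G$ be the image under $f$ of the stopping point. We call $x_{i|jk}$ an \textbf{exit map}.
\end{definition}

\begin{lemma}\label{lem:exit}
The map $x_{i|jk}\colon M_{n,\beta}^G\to W^G$ is a morphism. The points $x_{i|jk}(f)$ and $x_{j|ik}(f)$ are linked in $W^G$.
\end{lemma}

\begin{proof}
Both stopping points lie on the maximal connected union of still components containing the center. This proves the second claim.

For the first, the point is that mixed nodes cannot be smoothed inside the fixed locus. After passing to a further cover $\widetilde G$, choose an equivariant \'etale neighborhood of $f$ in the moduli stack \cite[\S4]{AHR}. Let $B$ be the reduced preimage of $M^G_{n,\beta}$ in it. The orbits in $B$ are finite and connected, so $\widetilde G$ acts trivially on $B$ and fiberwise on the family of curves over $B$. At a node of $C$ this family has a formal equation $uv=\delta$, where $u,v$ are eigenfunctions and $\delta$ is a function on the base, hence invariant. At a mixed node $uv$ has nonzero weight, so $\delta=0$.

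Thus every mixed node of $C$ persists in the nearby fibers. Conversely, every node of a nearby fiber specializes to a node of $C$ with the same weights. So the mixed nodes form disjoint sections of the family, \'etale locally on $B$, and their positions relative to one another and to the marked points are constant. The stopping point is the farthest from $p_i$ among the mixed nodes separating $p_i$ from $p_j$ and $p_k$, or is $p_i$ if there are none. It is therefore a section as well, and $x_{i|jk}$ is locally the composition of this section with the universal map.
\end{proof}

\subsection{The change of basis}

\begin{theorem}\label{thm:decomposition}
There is an algebraic operator $\Phi$ on $H\otimes R'$, with $\Phi\equiv\id\pmod q$, such that
\[
\Phi(\theta)\star\Phi(\eta)=\Phi(\theta\eta)\qquad\text{for all }\theta\in H,\ \eta\in\cR .
\]
\end{theorem}

\begin{proof}
For $\theta\in H$, the class $x_{1|23}^*\theta$ on $M_{3,\beta}^G$ is a localized equivariant class on $M_{3,\beta}$. Define a bilinear operation $\star_\theta$ on $H\otimes R'$ by
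\[
(a\star_\theta b,c)=\sum_\beta q^{\deg\beta}\int_{[M_{3,\beta}]^\vir}\ev_1^*a\,\ev_2^*b\,\ev_3^*c\;x_{1|23}^*\theta ,
\]
so that $\star_1=\star$. Put $\Phi(\theta)=1\star_\theta1$. This operator is algebraic by \eqref{eq:localization}. It is the identity modulo $q$, because $M_{3,0}=W$ and $x_{1|23}$ is then the identity of $W^G$.

We claim that for $\theta\in H$ and $\eta\in\cR$,
\begin{equation}\label{eq:key}
(a\star_\theta b,\ c\star_\eta d)=(a\star_{\theta\eta}c,\ b\star d).
\end{equation}
To see this, apply \eqref{eq:wdvv} to the classes
\[
\alpha=\ev_1^*a\,\ev_2^*b\,\ev_3^*c\,\ev_4^*d\;\,x_{1|23}^*\theta\;\,x_{3|14}^*\eta
\]
on the spaces $M_{4,\beta}$, and sum over $\beta$ with weights $q^{\deg\beta}$. Denote the gluing point by $\bullet$. We insert the K\"unneth decomposition of the diagonal at $\bullet$; its odd part contributes nothing, since all other insertions are even.

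For the partition $12|34$, the glued curve consists of $(C',p_1,p_2,\bullet)$ and $(C'',p_3,p_4,\bullet)$. The center of $p_1,p_2,p_3$ is the center of the three marked points of $C'$, and the center of $p_3,p_1,p_4$ is that of $C''$. Hence the two exit maps in $\alpha$ pull back to the map $x_{1|23}$ of the first factor and the map $x_{1|23}$ of the second factor. We obtain the left side of \eqref{eq:key}.

For the partition $13|24$, the glued curve consists of $(C',p_1,p_3,\bullet)$ and $(C'',p_2,p_4,\bullet)$. Now both centers are the center of $C'$, and the two exit maps pull back to the maps $x_{1|23}$ and $x_{2|13}$ of the first factor. By Lemma~\ref{lem:exit}, the classes $x_{2|13}^*\eta$ and $x_{1|23}^*\eta$ agree on every variety $Z$ in \eqref{eq:localization}. So in the integral over the first factor we may replace $x_{1|23}^*\theta\;x_{2|13}^*\eta$ by $x_{1|23}^*(\theta\eta)$. We obtain the right side of \eqref{eq:key}.

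Setting $a=b=\eta=1$ in \eqref{eq:key} gives $(\Phi(\theta),c\star d)=(1\star_\theta c,d)$. Thus $1\star_\theta c=\Phi(\theta)\star c$ for all $\theta\in H$. Setting instead $a=b=c=1$, we get
\[
(\Phi(\theta\eta),d)=(\Phi(\theta),1\star_\eta d)=(\Phi(\theta),\Phi(\eta)\star d)=(\Phi(\theta)\star\Phi(\eta),d)
\]
for all $d$, which is the assertion.
\end{proof}

\section{An obstruction to rationality}\label{sec:obstruction}

We first find out which fixed components can carry a simple eigenvalue. We then use the Seidel element to produce such a component.

\subsection{Varieties of dimension at most three}

\begin{proposition}\label{prop:small}
Let $F$ be a smooth connected projective variety of dimension at most three. Let $\sigma$ be a $K$-linear endomorphism of $H(F)_K$ which preserves each $H^{(k)}(F)_K$ and commutes with cup product by $\cR(F)$. Suppose that $\sigma$ has an eigenvalue of algebraic multiplicity one on $H^{(2)}(F)_K$. Then $h^{2,0}(F)=1$, and $\sT^2(F)\cong\sT^2(S)$ for a smooth projective surface $S$ with $p_g(S)=1$.
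\end{proposition}

\begin{proof}
Since $H^{(2)}(F)\neq0$, the variety $F$ is a surface or a threefold, and $h^{2,0}(F)>0$.

Suppose that $F$ is a surface or a non-uniruled threefold. By Lemma~\ref{lem:constant}, $H^{(2)}(F)\subset\cR(F)$. So $\sigma$ acts on $H^{(2)}(F)_K$ as cup product with $\sigma(1)$, which is a scalar plus a nilpotent operator. Therefore $\dim H^{(2)}(F)=1$. For a threefold this dimension is $2h^{2,0}(F)$, so $F$ is a surface with $p_g=1$, and we take $S=F$.

Suppose that $F$ is a uniruled threefold. Its maximal rationally connected fibration $F\dashrightarrow S$ has a smooth projective base of dimension at most two, and it identifies $H^{2,0}(F)$ with $H^{2,0}(S)$ \cite[IV.3.8 and IV.5]{Kollar-curves}. So $S$ is a surface. Resolve the fibration by a birational morphism $\rho\colon F'\to F$ and a morphism $\pi\colon F'\to S$, with $F'$ smooth and projective. The pullbacks $\rho^*$ and $\pi^*$ are injective on cohomology and bijective on $H^{2,0}$, whence $\sT^2(F)\cong\sT^2(F')\cong\sT^2(S)$.

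For $\delta\in H^{1,1}(F)$, let $\ell(\delta)$ be the degree of $\rho^*\delta$ on a general fiber of $\pi$. Then
\[
\int_F\delta\,\omega\,\overline{\omega'}=\ell(\delta)\int_S\omega\,\overline{\omega'}
\qquad\text{for all }\omega,\omega'\in H^{2,0}(F).
\]
Let $h$ be ample, so that $\ell(h)>0$. Poincar\'e duality gives $\delta\omega=\ell(\delta)\ell(h)^{-1}h\omega$. Hence for any $\gamma\in H^{(0)}(F)_K$ we have $\gamma\omega=c\,\omega+c'h\omega$, with $c,c'\in K$ independent of $\omega$. By Lemma~\ref{lem:constant},
\[
\sigma(\omega)=\sigma(1)\,\omega,\qquad\sigma(h\omega)=\sigma(h)\,\omega .
\]
So on $H^{(2)}(F)_K=H^{2,0}(F)_K\oplus hH^{2,0}(F)_K$ the operator $\sigma$ is a direct sum of $h^{2,0}(F)$ copies of one $2\times2$ matrix. A simple eigenvalue forces $p_g(S)=h^{2,0}(F)=1$.
\end{proof}

\subsection{Rational fourfolds}

\begin{theorem}\label{thm:criterion}
Let $X$ be a smooth projective rational fourfold with $h^{3,1}(X)=1$. Then there is a smooth projective surface $S$ with $p_g(S)=1$ and an isomorphism of rational Hodge structures $\sT^4(X)\cong\sT^2(S)(-1)$. In particular, $\dim\sT^4(X)\leq21$.
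\end{theorem}

\begin{proof}
As $X$ is rational, $H^{2,0}(X)=H^{4,2}(X)=0$, and $H^{(2)}(X)$ is the line $H^{3,1}(X)$. The Hodge structure $\sT=\sT^4(X)$ is simple, because in any direct sum decomposition one summand contains this line.

Take $W$ from Proposition~\ref{prop:cobordism} with $Y=\PP^4$, and take $s,s'$ from Theorem~\ref{thm:seidel}. Let $I\subset H$ be the complex span of all rational Hodge substructures of the groups $H^{2j}(F,\Q)$ which are isomorphic to Tate twists of $\sT$, where $F$ runs over the fixed components. Put $I^{(2)}=I\cap H^{(2)}$. This space contains $H^{3,1}(X)$. Since $\sT$ is simple, algebraic operators preserve $I^{(2)}\otimes R'$.

\medskip\noindent
\textbf{Step 1: two simple eigenvalues.}
Let $V$ be either $H^{(2)}$ or $I^{(2)}$, and let $\chi_V(y)$ be the characteristic polynomial of $s\star(-)$ on $V_K$. The $\C[\lambda]$-module $H_G\cap V[\lambda^{\pm1}]$ is free of rank $\dim V$. It is preserved by the $q$-coefficients of $s\star(-)$ and $s'\star(-)$. Therefore $\chi_V\in R[y]$, and $\chi_V(0)$ divides a power of $q$ in $R$, because $s\star s'=q^m$.

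Modulo $q$, the operator $s\star(-)$ is cup product with $[X]$. This class restricts to $\lambda+c_1(N_{X/W})$ on $X$ and to zero on the other fixed components. Since $H^{4,2}(X)=0$, we find
\begin{equation}\label{eq:reduction}
\chi_V(y)\equiv y^{\dim V-1}(y-\lambda)\pmod q .
\end{equation}

The ring $R$ is factorial. Let $P\in R[y]$ be the monic irreducible factor of $\chi_{I^{(2)}}$ whose reduction is divisible by $y-\lambda$. Then $P(0)$ divides a power of $q$, so its lowest nonzero $q$-coefficient is a unit of $\C[\lambda]$. If $P$ were linear, that coefficient would be $-\lambda$. Hence $\deg P\geq2$.

By Gauss's lemma, $P$ is irreducible over the fraction field of $R$, so its roots in $K$ are distinct. It divides $\chi_{H^{(2)}}$, and by \eqref{eq:reduction} it does so exactly once. Thus \emph{$s\star(-)$ has at least two simple eigenvalues on $H^{(2)}_K$ whose eigenlines lie in $I^{(2)}_K$}.

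\medskip\noindent
\textbf{Step 2: the fixed component.}
Let $\Phi$ be as in Theorem~\ref{thm:decomposition}. It is invertible and preserves $I^{(2)}_K$ and each $H^{(k)}_K$. So the conclusion of Step~1 also holds for the operator
\[
\sigma(\theta)=\Phi^{-1}\bigl(s\star\Phi(\theta)\bigr)
\]
on $H_K$. By Theorem~\ref{thm:decomposition}, $\sigma$ commutes with cup product by $\cR$. In particular it commutes with the projectors $1_F$, so each of the two eigenlines lies in a single summand $H^{(2)}(F)_K$.

Now $H^{(2)}(X)$ is one-dimensional and $H^{(2)}(\PP^4)=0$. Hence one of the eigenlines lies in $H^{(2)}(F)_K$ for a fixed component $F$ of dimension at most three. Proposition~\ref{prop:small} gives $h^{2,0}(F)=1$ and $\sT^2(F)\cong\sT^2(S)$ for a surface $S$ with $p_g(S)=1$.

The eigenline also lies in $I^{(2)}_K$, so a Tate twist of $\sT$ occurs in the cohomology of $F$. It occurs in $H^2(F)$, or in $H^4(F)\cong H^2(F)(-1)$ with $F$ a threefold. In both cases $\sT(1)$ embeds in $H^2(F,\Q)$. Its image is simple, and its complexification contains the line $H^{2,0}(F)$. Therefore $\sT(1)\cong\sT^2(F)\cong\sT^2(S)$.

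\medskip\noindent
\textbf{Step 3: the rank.}
Blowing up points does not change $\sT^2(S)$, so we may assume that $S$ is minimal. Since $p_g(S)>0$, we have $c_1(S)^2\geq0$. Noether's formula reads
\[
12\,(2-h^{1,0}(S))=c_1(S)^2+2-4h^{1,0}(S)+b_2(S),
\]
so $b_2(S)=22-8h^{1,0}(S)-c_1(S)^2\leq22$. As $\sT^2(S)$ is orthogonal to an ample class, its dimension is at most $21$.
\end{proof}

\subsection{Cubic fourfolds}

\begin{theorem}\label{thm:cubic}
Let $X\subset\PP^5$ be a smooth cubic fourfold such that $H^4_{\mathrm{prim}}(X,\Q)$ contains no nonzero Hodge class. Then $X$ is irrational. The hypothesis holds outside a countable union of divisors in the moduli space, so the very general cubic fourfold is irrational.
\end{theorem}

\begin{proof}
The nonzero Hodge numbers of $H^4_{\mathrm{prim}}(X)$ are $h^{3,1}=h^{1,3}=1$ and $h^{2,2}=20$. The cubics with a nonzero primitive Hodge class form a countable union of divisors. Both facts can be found in \cite{Hassett}. The orthogonal complement of $\sT^4(X)$ in $H^4_{\mathrm{prim}}(X,\Q)$ consists of Hodge classes, so it vanishes. Thus $\dim\sT^4(X)=22$, and $X$ is irrational by Theorem~\ref{thm:criterion}.
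\end{proof}

\begin{remark}
A very general Gushel--Mukai fourfold also has $h^{3,1}=1$ and $\dim\sT^4=22$, so Theorem~\ref{thm:criterion} reproves its irrationality, due to Benedetti, Manivel and Perrin \cite{BMP}. The blowup theorem yields finer information that we do not recover. For instance, Gu\'er\'e \cite{Guere,Guere-integral} shows that for a rational cubic the surface $S$ can be taken to be a K3 surface.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{AHR} J.~Alper, J.~Hall, D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020), 675--738.

\bibitem{Behrend} K.~Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. 127 (1997), 601--617.

\bibitem{BFGMP} V.~Benedetti, A.~Fay, J.~Gu\'er\'e, L.~Manivel, N.~Perrin, \emph{An atomic criterion for irrationality without quantum computations}, arXiv:2607.26718.

\bibitem{BMP} V.~Benedetti, L.~Manivel, N.~Perrin, \emph{Quantum cohomology and irrationality of Gushel--Mukai fourfolds}, arXiv:2603.17487.

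\bibitem{BB} A.~Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973), 480--497.

\bibitem{EG} D.~Edidin, W.~Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. 120 (1998), 619--636.

\bibitem{Givental-equivariant} A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices 1996, no.~13, 613--663.

\bibitem{Givental-elliptic} A.~Givental, \emph{Elliptic Gromov--Witten invariants and the generalized mirror conjecture}, in: Integrable systems and algebraic geometry, World Scientific, 1998, 107--155.

\bibitem{GP} T.~Graber, R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999), 487--518.

\bibitem{Guere} J.~Gu\'er\'e, \emph{On the irrationality of cubic fourfolds}, arXiv:2603.04518.

\bibitem{Guere-integral} J.~Gu\'er\'e, \emph{Integral Hodge structures and atoms of fourfolds}, arXiv:2610.40811.

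\bibitem{Hassett} B.~Hassett, \emph{Special cubic fourfolds}, Compositio Math. 120 (2000), 1--23.

\bibitem{Iritani-shift} H.~Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017), 315--343; arXiv:1411.6840.

\bibitem{Iritani-blowup} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem{Kollar-curves} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Kollar-resolution} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton University Press, 2007.

\bibitem{Kulikov} V.~S.~Kulikov, \emph{A remark on the nonrationality of a generic cubic fourfold}, Mat. Zametki 83 (2008), 61--68.

\bibitem{Lectures} \emph{$9\frac12$ Lectures in Atom Theory}, arXiv:2612.15096.

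\bibitem{MO} D.~Maulik, A.~Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).

\bibitem{MT} D.~McDuff, S.~Tolman, \emph{Topological properties of Hamiltonian circle actions}, Int. Math. Res. Pap. 2006, Art. 72826.

\bibitem{Mumford} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969), 195--204.

\bibitem{OpenAI} OpenAI, \emph{Irrational cubic fourfolds with geometric K3 categories}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem{Quillen} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. 94 (1971), 549--572.

\bibitem{Seidel} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997), 1046--1095.

\bibitem{Teleman} C.~Teleman, \emph{Gauge theory and mirror symmetry}, Proceedings of the ICM, Seoul 2014, vol.~II, 1309--1332.

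\bibitem{Wlodarczyk} J.~W\l odarczyk, \emph{Birational cobordisms and factorization of birational maps}, J. Algebraic Geom. 9 (2000), 425--449.

\bibitem{Zarhin} Yu.~G.~Zarhin, \emph{Algebraic cycles over cubic fourfolds}, Boll. Un. Mat. Ital. B (7) 4 (1990), 833--847.

\end{thebibliography}

\end{document}
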